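\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\T}{\mathbb T^2}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\yy}{\langle y\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We construct stationary critical points $u\in H^1(\Omega;\Sp)$ of the three-dimensional Oseen-Frank energy that are discontinuous at every point. They exist as soon as the bend constant is large compared with the twist constant, and their scale-invariant energy can be made arbitrarily small on all balls at once. The partial regularity theorem of Evans and Bethuel therefore fails for anisotropic energies, including the limit energy of the Landau-de Gennes model. This settles in the negative the question of energy decay for stationary $W$-harmonic maps, left open by Contreras and Lamy. If stationarity is dropped, the construction works for every choice of unequal elastic constants: smallness of the scale-invariant energy on all balls forces weak solutions to be continuous if and only if the three constants coincide. The proof is by convex integration, with exponentially thin tubes across which the map travels slowly along a meridian.
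\end{abstract}

\title{Nowhere continuous stationary maps with anisotropic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded open set. The Oseen-Frank energy of a map $u\colon\Omega\to\Sp$ is $\int_\Omega W(u,\nabla u)$, where
\begin{align*}
2W(u,\nabla u)&=k_1(\dv u)^2+k_2(u\cdot\curl u)^2+k_3\abs{u\times\curl u}^2\\
&\quad+k_4\left(\tr(\nabla u)^2-(\dv u)^2\right),
\end{align*}
and $k_1,k_2,k_3>0$ are the splay, twist and bend constants. We write $W=W(z,\xi)$, with $(\nabla u)_{ij}=\partial_ju_i$, and we take divergences of matrices row by row. A map $u\in H^1(\Omega;\Sp)$ is a \emph{weak solution} if
\begin{equation}\label{eq:weak}
\int_\Omega W_\xi(u,\nabla u):\nabla[Z(x,u)]+W_z(u,\nabla u)\cdot Z(x,u)=0
\end{equation}
for all $Z\in C_c^\infty(\Omega\times\Sp;\R^3)$ with $Z(x,z)\perp z$. A weak solution is \emph{stationary} if it is also critical under deformations of the domain, that is, if
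\begin{equation}\label{eq:stat}
\dv T(u)=0,\qquad T_{ij}(u):=W\delta_{ij}-\partial_iu\cdot W_{\xi_j},
\end{equation}
in the sense of distributions. Here $\xi_j$ is the $j$-th column of $\xi$. Minimizers and smooth solutions are stationary. The term with $k_4$ is a null Lagrangian and affects neither \eqref{eq:weak} nor \eqref{eq:stat}.

When $k_1=k_2=k_3$, weak solutions are weakly harmonic maps. Rivi\`ere \cite{riviere} showed that these may be discontinuous everywhere. Stationary ones are smooth outside a closed $\mathcal H^1$-null set, by the theorem of Evans \cite{evans}, extended to all compact targets by Bethuel \cite{bethuel}. For general targets the singular set can have dimension one \cite{jly}. The proof of partial regularity has two independent parts:
\begin{itemize}
\item stationarity makes $r^{-1}\int_{B_r(x)}\abs{\nabla u}^2$ monotone in $r$, so that smallness on one ball propagates to smaller balls;
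\item a weak solution is smooth if $\abs{\nabla u}^2$ is small in the Morrey norm
\[
\norm{g}_*:=\sup_{x\in\R^3,\ r>0}\ \frac1r\int_{B_r(x)\cap\Omega}\abs g,
\]
thanks to a compensation structure in the equation \cite{evans,bethuel,rs}.
\end{itemize}

For unequal constants the regularity theory has rested on minimality. Minimizers are smooth outside a closed set of dimension less than one \cite{hkl86,hkl88}, and near the boundary \cite{dfww}. See \cite{luckhaus} for general targets, and \cite{hong04,hong07} for equilibria obtained by minimizing modified energies. The absence of a monotonicity formula is singled out as a basic obstacle in \cite{linliu}. Contreras and Lamy \cite{cl} obtained uniform small energy estimates for minimizers of singularly perturbed anisotropic energies, by comparison with the limiting minimizers. They point out \cite[\S~2.1]{cl} that the corresponding energy decay is unknown for stationary maps, and that this prevents their method from reaching critical points.

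\subsection*{Failure of partial regularity.}

We show that there is no such decay, and that a monotonicity formula would not be enough to restore it.

\begin{thm}\label{t:stat}
Assume $k_3\geq10^6k_2$, with $k_1>0$ arbitrary. There exists $\tau>0$ such that, for every $u_0\in C^\infty(\overline\Omega;\Sp)$ and $\eta>0$, there is a stationary weak solution $u$ with $u-u_0\in H^1_0(\Omega;\R^3)$, $\norm{u-u_0}_{L^2}\leq\eta$, and the following properties.
\begin{itemize}
\item[a)] The essential oscillation of $u\otimes u$ on every nonempty open subset of $\Omega$ is at least $\tau$. In particular $u$ is nowhere continuous.
\item[b)] $\displaystyle\lim_{r\to0}\ \sup_x\ \frac1r\int_{B_r(x)\cap\Omega}\abs{\nabla u}^2=0$.
\item[c)] If $u_0$ is constant, then $\Vert\abs{\nabla u}^2\Vert_*\leq\eta$.
\end{itemize}
\end{thm}

The second part of the isotropic theory is destroyed by any amount of anisotropy.

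\begin{thm}\label{t:weak}
If $k_1,k_2,k_3$ are not all equal, the conclusions of Theorem~\ref{t:stat} hold with ``weak solution'' in place of ``stationary weak solution''. Consequently, weak solutions with sufficiently small $\Vert\abs{\nabla u}^2\Vert_*$ are all continuous if and only if $k_1=k_2=k_3$.
\end{thm}

The ``if'' part of the last sentence is the result of \cite{evans,rs} recalled above.

The mechanism is as follows. Given a smooth map with Euler-Lagrange residual $f$, we insert a fine array of parallel tubes with direction $t$. Across each tube the map moves along a meridian with pole $t$, as a slowly varying function of the logarithm of the distance to the axis. This transfers $f$ to the cores of the tubes. The transfer preserves a norm of $f$ that depends on the angle between $u$ and $t$, and this dependence is trivial only if $k_1=k_2=k_3$. By changing $t$ at each step we make the residual decay geometrically, which gives Theorem~\ref{t:weak}.

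To obtain stationarity we also keep track of a stress $R$ such that $\dv(T(u)+R)=0$. It stands for the stress of the tubes not yet inserted. Each tube uses up part of $R$ and passes another part to its core. We need a convex cone of stresses that is preserved by this operation, and this is where large anisotropy is used.

\begin{rem}\label{r:credit}
Several ideas come from earlier work. The iteration on subsolutions goes back to Nash \cite{nash} and De Lellis and Sz\'ekelyhidi \cite{dls}. Arrays of straight tubes are the Mikado flows of \cite{ds}, and concentration in convex integration is due to \cite{bv}. The radius of our cores is the critical one of Cioranescu and Murat \cite{cm}. Slow motion along a closed curve is the source of Frehse's discontinuous solution \cite{frehse}. Convex integration gives irregular solutions of elliptic systems in \cite{ms,sz} by a different method, which for polyconvex energies is obstructed by stationarity \cite{ddkt}.
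\end{rem}

\begin{rem}\label{r:limits}
The constant $10^6$ is not optimized. We do not know whether stationary solutions are partially regular when the constants are unequal but close. Our results make no claim about minimizers, about a priori estimates for smooth solutions, or about critical points of the singularly perturbed energies of \cite{cl}.
\end{rem}

\subsection*{The Landau-de Gennes elastic energy.}

In \cite{cl}, a $W$-harmonic map is a critical point of a positive definite quadratic form in the gradient, among maps into a manifold $\mathcal N$. The main example there is
\[
W_{LdG}(\nabla Q)=L_1\abs{\nabla Q}^2+L_2\,\partial_jQ_{ik}\partial_kQ_{ij}+L_3\,\partial_jQ_{ij}\partial_kQ_{ik},
\]
with $\mathcal N=\{s_\star(z\otimes z-I/3):z\in\Sp\}$. For $Q=s_\star(u\otimes u-I/3)$, a direct computation gives $W_{LdG}(\nabla Q)=W(u,\nabla u)$ with
\[
k_1=k_3=2s_\star^2(2L_1+L_2+L_3),\quad k_2=4s_\star^2L_1,\quad k_4=2s_\star^2(2L_1+L_2).
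\]
Vector fields on $\mathcal N$ lift to $\Sp$, so $Q$ is a weak or stationary solution whenever $u$ is. Theorems~\ref{t:stat} and \ref{t:weak} thus contain the following.

\begin{thm}\label{t:LdG}
Assume $L_1>0$ and $2L_1+L_2+L_3>0$, and let $\eta>0$.
\begin{itemize}
\item[a)] If $L_2+L_3\neq0$, there is a nowhere continuous weakly $W_{LdG}$-harmonic map $Q\in H^1(\Omega;\mathcal N)$ with $\Vert\abs{\nabla Q}^2\Vert_*\leq\eta$.
\item[b)] If $L_2+L_3\geq2\cdot10^6L_1$, this map can be taken stationary.
\end{itemize}
\end{thm}

Case b) includes positive definite forms, for instance with $L_2=0$ and $L_3$ large. A decay estimate as in \cite[Lemma~2.2]{cl} would imply H\"older continuity under a small energy assumption, so it is false for stationary maps. The same holds in every dimension $n>3$: extend $Q$ independently of $x_4,\dots,x_n$ and add $\sum_{i>3}\abs{\partial_iQ}^2$ to the energy.

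Section~\ref{s:tubes} describes the insertion of one array of tubes. Section~\ref{s:iter} iterates it and proves Theorems~\ref{t:stat} and \ref{t:weak}. Two lemmas, on the profile of a tube and on the divergence equation, are proved in the appendices.

\section{Insertion of tubes}\label{s:tubes}

Multiplying $W$ by a constant, we assume $k_2k_3=1$. We take $k_4=\min(k_1,k_2,k_3)$, so that $2W(z,\xi)\geq k_4\abs\xi^2$ for $z\in\Sp$. Smooth on $\overline\Omega$ means smooth on a neighborhood of $\overline\Omega$. For a smooth map $u$ let
\[
f(u):=(I-u\otimes u)(W_z-\dv W_\xi),
\]
so that the left-hand side of \eqref{eq:weak} equals $\int f(u)\cdot Z(x,u)$. The density satisfies $W(Sz,S\xi S^T)=W(z,\xi)$ for all $S\in O(3)$. The chain rule and the derivative of this relation at $S=I$ give the balances of force and torque \cite{ericksen}:
\begin{align}
\dv T(u)&=(\nabla u)^Tf(u),\label{eq:force}\\
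\big(T(u)+f(u)\otimes u\big):\Gamma&=-\partial_j\big(W_{\xi_j}\cdot\Gamma u\big)\qquad\text{for constant }\Gamma=-\Gamma^T.\label{eq:torque}
\end{align}

For $t,z\in\Sp$ with $z\neq\pm t$, define $\psi=\psi(z,t)\in(0,\pi)$ and unit vectors $n\perp t$, $e\perp z$ by
\[
z=\cos\psi\,t+\sin\psi\,n,\qquad e=-\sin\psi\,t+\cos\psi\,n.
\]
Let $A_z(\nu)$ be the symmetric operator on $z^\perp$ with $w\cdot A_z(\nu)w=2W(z,w\otimes\nu)$, and set
\begin{equation}\label{eq:h}
h(\psi):=\fint_{\Sp\cap t^\perp}e\cdot A_z(\nu)^{-1}e\,d\nu,\qquad m:=h^{-1/2},\qquad\varrho(\psi):=\frac65+\frac12\int_\psi^\pi m.
\end{equation}
By invariance $h$ depends only on $\psi$. It is smooth and positive on $[0,\pi]$. We define
\[
p(z,t):=m(\psi)\,e,\qquad X(z,t):=\big(\varrho(\psi)\,t+m(\psi)\,n\big)\otimes t.
\]
Since $n\otimes t-t\otimes n=e\otimes z-z\otimes e$,
\begin{equation}\label{eq:Xsym}
X(z,t)-p(z,t)\otimes z\quad\text{is symmetric.}
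\end{equation}

Fix $\vartheta\in(0,1)$, to be chosen in Section~\ref{s:iter}, and let $c_0:=\frac\vartheta8\min m$. We call $(z,c)$ \emph{admissible} if $\psi(z,t)\in[\vartheta/2,\pi-\vartheta/2]$ and $0\leq c\leq c_0$. For such a pair, let $\gamma(\sigma)$, $0\leq\sigma\leq2$, be the curve that starts at $z$ and moves along its meridian according to
\begin{equation}\label{eq:ode}
\frac{d\psi}{d\sigma}=\frac{c}{m(\psi)}.
\end{equation}
It stays at distance at least $\vartheta/4$ from the poles. We put $z_1:=\gamma(1)$ and
\[
p_0:=c\,p(z,t),\quad p_1:=c\,p(z_1,t),\quad X_0:=c\,X(z,t),\quad X_1:=c\,X(z_1,t).
\]
From \eqref{eq:h} and \eqref{eq:ode},
\begin{equation}\label{eq:trace}
\tr X_0-\tr X_1=\tfrac12c^2.
\end{equation}
If $c=c_0$, then $\abs{z\otimes z-z_1\otimes z_1}\geq\sqrt2\,\tau$, where $\tau:=\sin(c_0/\max m)$.

Given $t$, we use an orthonormal frame with $e_3=t$ and write $x=(x',x_3)$. Let $\delta\geq0$ be a smooth radial function supported in the unit disc of $\R^2$, with integral one. For small $\e>0$ set
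\[
r_\e:=\exp(-2\pi/\e),\qquad\delta_\e(y):=r_\e^{-2}\delta(y/r_\e),\qquad\yy:=\max(\abs y,r_\e).
\]
We also view $\delta_\e$ and $\yy$ as functions on $\T=\R^2/\mathbb Z^2$, identified with $[-\frac12,\frac12]^2$. Note that $\int_{\T}\e\yy^{-2}$ is bounded. The goal of this section is the following statement.

\begin{prop}\label{p:insert}
Let $u\in C^\infty(\overline\Omega;\Sp)$, $t\in\Sp$ and $b>0$. Let $U\Subset\Omega$ be an open cube and $c\in C_c^\infty(U)$, with $(u(x),c(x))$ admissible for all $x\in U$. Let $z_1,p_i,X_i$ be the corresponding functions on $U$, with $p_i$ and $X_i$ extended by zero. Set $\lambda:=(b/\e)^{1/2}$.

For small $\e$ there exist $u_\e\in C^\infty(\overline\Omega;\Sp)$ equal to $u$ outside the support of $c$, a field $N_\e\in C^\infty(\overline\Omega;\R^{3\times3})$, and smooth functions $\omega_\e\geq0$ on $\T$ with $\int_{\T}\omega_\e\to0$, such that the following holds in $\Omega$. All functions of $y$ are evaluated at $y=\lambda x'$.
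\begin{itemize}
\item[(i)] $\abs{u_\e-u}+\mathbf 1_U\delta_\e\abs{u_\e-z_1}+\abs{f(u_\e)-f(u)+b(p_0-\delta_\e p_1)}\leq\omega_\e$.
\item[(ii)] $\abs{\nabla(u_\e-u)}^2\leq C_0\,b\,\mathbf 1_U\,\e\yy^{-2}+\omega_\e$, where $C_0$ depends only on $W$ and $\vartheta$.
\item[(iii)] $\dv(T(u_\e)-T(u)+N_\e)=0$, the matrix $N_\e-f(u_\e)\otimes u_\e+f(u)\otimes u$ is symmetric, and
\[
\abs{N_\e+b(X_0-\delta_\e X_1)}\leq\omega_\e.
\]
\item[(iv)] If $c=c_0$ on a nonempty open set, there are two points of $U$ at which the values of $u_\e\otimes u_\e$ differ by more than $\tau$.
\end{itemize}
\end{prop}

In words, the residual $bp_0$ and the stress $bX_0$ are removed from the bulk, and replaced by $bp_1$ and $bX_1$ in the cores.

\subsection{The profile of one tube}

In the next lemma, maps of $y\in\R^2$ are regarded as maps on $\R^3$ independent of the third variable. This gives a meaning to $f(v)$ and $T(v)$. We set
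\[
\mu_\e(y):=\e+\e^2\yy^{-2}+\e r_\e\yy^{-3},\qquad\text{so that }\int_{\T}\mu_\e\lesssim\e.
\]

\begin{lem}\label{l:profile}
For admissible $(z,c)$ and small $\e$ there are smooth maps $v\colon\R^2\to\Sp$ and $\kappa\colon\R^2\to z^\perp$, depending smoothly on $(z,c)$, with the following properties.
\begin{itemize}
\item[(a)] $v=z$ for $\abs y\geq1/4$. The map $\kappa$ does not depend on $\e$, is supported in $1/8\leq\abs y\leq1/4$, and $\int\kappa=p_0$. If $c=0$, then $v\equiv z$ and $\kappa\equiv0$. Both $v$ and $\kappa$ commute with the reflection $S$ across the plane spanned by $t$ and $z$.
\item[(b)] For $\abs y\leq1/4$ we have $\abs{v-z}\lesssim\e\log(1/\yy)$ and $\abs{\nabla^jv}\lesssim\e\yy^{-j}$ for each $j\geq1$. For $\abs y\leq r_\e$ we have $\abs{v-z_1}\lesssim\e$.
\item[(c)] $f(v)=\e(\delta_\e p_1-\kappa+\mathcal E)$, where $\abs{\mathcal E}+\yy\abs{\nabla\mathcal E}\lesssim\mu_\e$.
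\item[(d)] $\int_{\R^2}T(v)\,dy=\e(X_0-X_1)+O(\e^2)$.
\end{itemize}
The constants depend only on $W$ and $\vartheta$. The same estimates hold after any fixed number of differentiations with respect to $(z,c)$.
\end{lem}

The proof is in Appendix~\ref{a:profile}. Both there and below we use spherical coordinates $(\psi,\varphi)$ with pole $t$. A map of $y$ with coordinate expression $\zeta$ has energy density $\frac12\mathbf a_\zeta[\nabla\zeta]$. Here $\mathbf a_z$ is a positive definite symmetric operator on $\R^{2\times2}$, smooth in $z$, and $\mathbf a_z[\xi]=\mathbf a_z\xi:\xi$. We write $\mathcal L_z:=-\dv_y(\mathbf a_z\nabla_y\,\cdot\,)$ for the operator with frozen coefficients. Its values are covectors at $z$, which we identify with vectors of $z^\perp$ by the round metric.

\subsection{Correction of the stress}

For a matrix field $Y(x,y)$, $\dv_y$ denotes the divergence taken with $(\partial_{y_1},\partial_{y_2},0)$. We write $(r,\theta)$ for polar coordinates in $y$.

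\begin{lem}\label{l:div}
Let $Y_\e=Y^0_\e+Y^1_\e$ be smooth matrix fields on $\R^3\times\T$, with both terms vanishing for $x$ outside a fixed compact set. Let $\lambda\to\infty$ as $\e\to0$. Assume that $g_\e:=\dv_yY_\e^0$ is supported in $\abs y\leq1/4$ and that
\begin{equation}\label{eq:notorque}
\int_0^{2\pi}g_\e\cdot e_\theta\,d\theta=0\qquad\text{for all }x\text{ and }r.
\end{equation}
Assume also that, uniformly in $x$,
\[
\int_{\T}\abs{Y^0_\e}=O(1),\qquad\abs{\int_{\T}Y^0_\e}+\int_{\T}\abs y\abs{g_\e}+\norm{Y^1_\e}_{L^{3/2}(\T)}\to0,
\]
and likewise for each $x$-derivative of $Y^0_\e$ and $Y^1_\e$. Then there are smooth symmetric fields $\Sigma_\e$ on $\R^3$ and smooth functions $\omega_\e$ on $\T$ such that
\[
\dv\Sigma_\e=\dv[Y_\e(x,\lambda x')],\qquad\abs{\Sigma_\e(x)}\leq\omega_\e(\lambda x'),\qquad\int_{\T}\omega_\e\to0.
\]
\end{lem}

The proof is in Appendix~\ref{a:div}. Condition \eqref{eq:notorque} says that no torque acts about the axis of the tube. It will follow from the reflection symmetry of the profile, and it is the reason for moving along meridians.

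\subsection{Periodic arrays}

\begin{proof}[Proof of Proposition~\ref{p:insert}]
Let $v(x,y)$, $\kappa(x,y)$, $\mathcal E(x,y)$ be given by Lemma~\ref{l:profile} with parameters $(u(x),c(x))$, and extend them periodically in $y$. In this proof, $O(\cdot)$ bounds hold for each $x$-derivative as well. Their constants may depend on $u,c,b$, but not on $\e$. Set
\[
\tilde\mu_\e(y):=\lambda^{-1}\yy^{-1}.
\]
Then $\norm{\tilde\mu_\e}_{L^{3/2}(\T)}\to0$, and $\e\log(1/\yy)+\e\yy^{-1}\lesssim\tilde\mu_\e$.

\emph{Step 1: the map.} Since $\kappa-p_0$ has mean zero in $y$, there is a unique smooth periodic $K(x,y)$ with
\[
\mathcal L_{u(x)}K=\kappa-p_0,\qquad K(x,0)=0.
\]
It does not depend on $\e$. The coordinates of $u$ are smooth on the convex set $U$, and in these coordinates we define
\[
V(x,y):=v(x,y)+\e K(x,y),\qquad u_\e(x):=V(x,\lambda x').
\]
Where $c=0$ we have $V=u$, so $u_\e$ extends smoothly by $u$. By Lemma~\ref{l:profile}(b),
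\begin{equation}\label{eq:V}
V-v=O(\e\yy),\qquad V-u=O(\e\log(1/\yy)),\qquad\nabla^j_yV=O(\e\yy^{-j}).
\end{equation}
Also $V-z_1=O(\e)$ on the support of $\delta_\e$. This gives the first two bounds in (i).

Next, $\nabla(u_\e-u)=\lambda\nabla_yv+\lambda\e\nabla_yK+\nabla_x(V-u)$ and $\lambda^2\e=b$, which gives (ii). For (iv), take two points at distance $O(1/\lambda)$ in the open set where $c=c_0$, one with $y=0$ and one with $y=(\frac12,0)$. The values of $u_\e$ there are $z_1+o(1)$ and $u+o(1)$.

\emph{Step 2: residual and stress.} We claim that
\begin{align}
f(u_\e)&=f(u)+b(\delta_\e p_1-p_0+\mathcal E)+O(\tilde\mu_\e),\label{eq:fe}\\
T(u_\e)&=T(u)+\lambda^2T(v)+O(\tilde\mu_\e),\label{eq:Te}
\end{align}
as functions of $(x,y)$. Here $T(v)$, and $f(v)$ below, involve only $y$-derivatives.

The residual is a sum of terms that are linear in second derivatives or quadratic in first derivatives, with coefficients smooth in the value of the map. Substitute $\nabla=\nabla_x+\lambda\nabla_y$ and use \eqref{eq:V}.
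\begin{itemize}
\item The terms with only $x$-derivatives give $f(u)+O(\e\log(1/\yy))$.
\item The mixed terms are $O(\lambda\e\yy^{-1})=O(\tilde\mu_\e)$.
\item The terms with only $y$-derivatives give $\lambda^2f(v)+b\,\mathcal L_uK+O(\tilde\mu_\e)$. Indeed, replacing $V$ by $v$ in the coefficients of the derivatives of $v$ costs $O(\lambda^2\cdot\e\yy\cdot\e\yy^{-2})=O(\e\yy^{-1})$. The quadratic terms containing $\e\nabla_yK$ obey the same bound. Replacing $V$ by $u$ in the coefficient of $\nabla_y^2K$ costs $O(\e\log(1/\yy))$.
\end{itemize}
With Lemma~\ref{l:profile}(c) this proves \eqref{eq:fe}, and hence the rest of (i). The proof of \eqref{eq:Te} is the same, without the terms with second derivatives.

\emph{Step 3: the field $N_\e$.} Define
\[
M:=f(u_\e)\otimes u_\e-f(u)\otimes u+b(p_0\otimes u-\delta_\e p_1\otimes z_1).
\]
By \eqref{eq:V} and \eqref{eq:fe},
\[
M=M^0+O(\tilde\mu_\e),\qquad M^0:=b\big(\mathcal E\otimes v+\delta_\e p_1\otimes(v-z_1)\big).
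\]
The field $M^0$ is supported in $\abs y\leq1/4$, and both $M^0$ and $\yy\nabla_yM^0$ are $O(\mu_\e)$. We apply Lemma~\ref{l:div} to
\begin{align*}
Y_\e&:=T(u_\e)-T(u)+M-b(X_0-\delta_\e X_1),\\
Y_\e^0&:=\lambda^2T(v)+M^0-b(X_0-\delta_\e X_1).
\end{align*}
The difference $Y^1_\e$ is $O(\tilde\mu_\e)$. The field $Y^0_\e$ is bounded in $L^1(\T)$ by Lemma~\ref{l:profile}(b), and its mean is $O(\e)$ by Lemma~\ref{l:profile}(d). The first two columns of $X_0$ and $X_1$ vanish, so \eqref{eq:force} gives
\[
g_\e=\dv_yY^0_\e=\lambda^2(\nabla_yv)^Tf(v)+\dv_yM^0.
\]
This is supported in $\abs y\leq1/4$. Since $\abs y\nabla_yv=O(\e)$ and $\lambda^2f(v)$ is bounded in $L^1(\T)$, we get $\int\abs y\abs{g_\e}\lesssim\e$, and likewise for the $x$-derivatives.

For fixed $x$, the reflection $S$ of Lemma~\ref{l:profile}(a) fixes $z_1$ and $p_1$. By the invariance of $W$, we therefore have $g_\e(x,Sy)=Sg_\e(x,y)$. As $e_\theta(Sy)=-Se_\theta(y)$, condition \eqref{eq:notorque} holds.

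With $\Sigma_\e$ from Lemma~\ref{l:div}, set
\[
N_\e:=M-b(X_0-\delta_\e X_1)-\Sigma_\e.
\]
The divergence identity in (iii) holds by construction, and the symmetry follows from \eqref{eq:Xsym}. Finally $\abs{M-\Sigma_\e}$, like all the previous errors, is bounded by a smooth function of $y$ whose integral tends to zero. We let $\omega_\e$ be the sum of these functions.
\end{proof}

\section{The iteration}\label{s:iter}

\subsection{Dependence on the direction of the tubes}

Everything specific to the elastic constants is contained in the following lemma. Let
\[
\alpha(\psi):=\arctan\frac{m(\psi)}{\varrho(\psi)}\in\Big(0,\frac\pi2\Big),\qquad\psi\in[0,\pi].
\]

\begin{lem}\label{l:h}
\emph{(a)} If $k_1,k_2,k_3$ are not all equal, then $h'(\psi_*)>0$ for some $\psi_*\in(0,\pi)$.

\emph{(b)} If $k_3\geq10^6k_2$ and $\theta_0:=0.04$, then
\begin{equation}\label{eq:peak}
\theta_0+\max\big(\alpha(0),\alpha(\pi)\big)<\alpha(\theta_0).
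\end{equation}
\end{lem}

\begin{proof}
Let $a_i:=k_3/k_i$ and $d_i:=(\cos^2\psi+a_i\sin^2\psi)^{1/2}$ for $i=1,2$. For $w\perp z$,
\[
w\cdot A_z(\nu)w=k_1(w\cdot\nu)^2+k_2(w\cdot z\times\nu)^2+k_3(z\cdot\nu)^2\abs w^2.
\]
Take $\nu=\cos\phi\,n+\sin\phi\,t\times n$. The eigenvectors of $A_z(\nu)$ are $\nu-(z\cdot\nu)z$ and $z\times\nu$, with eigenvalues $k_i(d_i^2\cos^2\phi+\sin^2\phi)$ for $i=1,2$ respectively. Both have squared length $\cos^2\psi\cos^2\phi+\sin^2\phi$. Their scalar products with $e$ are $\cos\psi\cos\phi$ and $\pm\sin\phi$. For $s,d>0$, the substitution $\tan\phi$ gives
\[
\fint\frac{(\cos^2\phi,\ \sin^2\phi)\,d\phi}{(s^2\cos^2\phi+\sin^2\phi)(d^2\cos^2\phi+\sin^2\phi)}=\Big(\frac1{sd(s+d)},\ \frac1{s+d}\Big).
\]
Hence
\begin{equation}\label{eq:hformula}
h(\psi)=\frac{\abs{\cos\psi}}{k_1d_1(\abs{\cos\psi}+d_1)}+\frac1{k_2(\abs{\cos\psi}+d_2)}.
\end{equation}

(a) Formula \eqref{eq:hformula} gives $k_3h(\pi/2)=\sqrt{a_2}$ and
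\[
k_3h(\psi)=\frac{a_1+a_2}2+\frac{2a_1+2a_2-3a_1^2-a_2^2}8\,\psi^2+O(\psi^4).
\]
Suppose $h$ is constant and let $s=\sqrt{a_2}$. Then $a_1=2s-s^2$, and the vanishing of the quadratic coefficient reads $4s(s-1)^3=0$. So $a_1=a_2=1$. In all other cases $h$ is nonconstant, and we conclude because $h(\pi-\psi)=h(\psi)$.

(b) Since $k_2k_3=1$, we have $k_2\leq10^{-3}$ and $k_2d_2=(k_2^2\cos^2\psi+\sin^2\psi)^{1/2}$. The first term of \eqref{eq:hformula} is at most $1/(k_1d_1^2)\leq k_2/\sin^2\psi$. Therefore
\[
\frac1{\sin\psi+0.002}\leq h(\psi)\leq\frac1{\sin\psi}+\frac{0.001}{\sin^2\psi}.
\]
By the Cauchy-Schwarz inequality, $\frac12\int_0^\pi m\leq\frac12(\pi(2+0.002\pi))^{1/2}<1.26$. Thus $1.2\leq\varrho<2.5$, and
\[
\alpha(0),\alpha(\pi)\leq\frac{\sqrt{0.002}}{1.2}<0.0373.
\]
On the other hand $h(\theta_0)<26$, so $m(\theta_0)>0.196$ and $\alpha(\theta_0)>\arctan(0.0784)>0.078$.
\end{proof}

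\subsection{Reduction of the residual}\label{ss:residual}

We use three elementary facts about $\norm\cdot_*$. First, for measurable $E\subset\Omega$,
\begin{equation}\label{eq:M1}
\norm{\mathbf 1_E}_*\lesssim\abs E^{2/3}.
\end{equation}
Second, for $\omega\geq0$ on $\T$ we have $r^{-1}\int_{B_r}\omega(\lambda x')\lesssim\max(r,\lambda^{-1})^2\int_{\T}\omega$. Hence, for $\lambda\geq1$,
\begin{equation}\label{eq:M2}
\norm{\omega(\lambda x')}_*\leq C_\Omega\int_{\T}\omega.
\end{equation}
Third, if $g$ is Lipschitz on a cube $U$, then for every ball $B_r$,
\begin{equation}\label{eq:M3}
\frac1r\abs{\int_{B_r\cap U}g(x)\Big(\omega(\lambda x')-\int_{\T}\omega\Big)dx}\leq\frac{C_{g,U}}\lambda\int_{\T}\omega.
\end{equation}
For $r\leq1/\lambda$ this follows from the estimate preceding \eqref{eq:M2}. For larger $r$, split space into period cubes of side $1/\lambda$. Those inside $B_r\cap U$ contribute $O(\lambda^{-4})\int\omega$ each. The $O(\lambda^2r^2)$ cubes meeting its boundary contribute $O(\lambda^{-3})\int\omega$ each. Only $r\lesssim\operatorname{diam}U$ needs to be considered.

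Both iterations use the same procedure. Let $u\in C^\infty(\overline\Omega;\Sp)$ and $s>0$. Let $\mathcal G_s$ be the family of open cubes $U$ of the grid $s\mathbb Z^3$ with $\overline U\subset\Omega$, and let $x_U$ be their centers. Choose $c_U\in C_c^\infty(U;[0,c_0])$ equal to $c_0$ on a concentric cube, in such a way that
\[
E:=\Omega\setminus\bigcup_U\{c_U=c_0\}\quad\text{satisfies}\quad\abs E\to0\text{ as }s\to0.
\]
Suppose we have chosen $b_U>0$ and $t_U\in\Sp$ with $\psi(u(x_U),t_U)\in[\vartheta,\pi-\vartheta]$. If $s$ is small, Proposition~\ref{p:insert} applies in every cube. We use the same $\e$ in all of them and add an index $U$ to the resulting objects. Define $u':=u_{\e,U}$ in each $U$, and $u':=u$ elsewhere.

We write $o_s(1)$ for quantities that tend to zero uniformly as $s\to0$, and $o_\e(1)$ for those that tend to zero as $\e\to0$ with $s$ fixed. By Proposition~\ref{p:insert}, \eqref{eq:M2} and \eqref{eq:M3},
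\begin{equation}\label{eq:common}
\norm{u'-u}_{L^2}=o_\e(1),\qquad\Vert\abs{\nabla(u'-u)}^2\Vert_*\leq C\Big\Vert\sum_Ub_U\mathbf 1_U\Big\Vert_*+o_\e(1),
\end{equation}
with $C$ depending only on $W$ and $\vartheta$.

Given $\eta>0$, we say that $u'$ is an \emph{$\eta$-perturbation} of $u$ if:
\begin{itemize}
\item $u'\in C^\infty(\overline\Omega;\Sp)$, $u'-u$ has compact support in $\Omega$, and $\norm{u'-u}_{L^2}\leq\eta$;
\item for some $s\leq\eta$, every cube of $\mathcal G_s$ contains two points at which the values of $u'\otimes u'$ differ by more than $\tau$.
\end{itemize}
The procedure above produces such a map when $s\leq\eta$ and $\e$ is small.

\begin{lem}\label{l:stepweak}
Assume that $k_1,k_2,k_3$ are not all equal. For a suitable $\vartheta$ there exist $q\in(0,1)$ and $C$ with the following property. For every $\eta>0$, every $u\in C^\infty(\overline\Omega;\Sp)$ has an $\eta$-perturbation $u'$ with
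\[
\norm{f(u')}_*\leq q\norm{f(u)}_*+\eta,\qquad\Vert\abs{\nabla(u'-u)}^2\Vert_*\leq C\norm{f(u)}_*+\eta.
\]
\end{lem}

\begin{proof}
Take $\psi_*$ from Lemma~\ref{l:h}, and $\vartheta$ so small that $[\psi_*-\vartheta,\psi_*+\vartheta]$ lies in $(0,\pi)$ and $h'>0$ there. If $\psi(z,t)=\psi_*$ and $c=c_0$, then $\abs{p_1}=q\abs{p_0}$ for a constant $q<1$.

Write $f=f(u)$ and $f(x_U)=\abs{f(x_U)}e_U$, with $e_U$ a unit vector orthogonal to $u(x_U)$. Choose
\[
t_U:=\cos\psi_*\,u(x_U)-\sin\psi_*\,e_U,\qquad b_U:=\frac{\abs{f(x_U)}+s}{c_0m(\psi_*)}.
\]
On $\{c_U=c_0\}$ we then have $b_Up_{0,U}=f+o_s(1)$ and $b_U\abs{p_{1,U}}=q\abs f+o_s(1)$. On $E$ these functions are bounded independently of $s$. By Proposition~\ref{p:insert}(i) and \eqref{eq:M1}--\eqref{eq:M3},
\begin{align*}
\norm{f(u')}_*&\leq\Big\Vert\,\Big|f-\sum_Ub_Up_{0,U}\Big|+\sum_Ub_U\abs{p_{1,U}}\,\Big\Vert_*+o_\e(1)\\
&\leq q\norm f_*+o_s(1)+o_\e(1).
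\end{align*}
The second estimate follows from \eqref{eq:common}. We fix $s$ first, and then $\e$.
\end{proof}

\subsection{An invariant cone of stresses}

In this subsection and the next we assume \eqref{eq:peak}. Fix $\vartheta<\theta_0$ so small that $3\vartheta\leq\min\alpha$ and
\begin{equation}\label{eq:vartheta}
\theta_0+\vartheta+\alpha(\psi)\leq\alpha(\theta_0)\qquad\text{for }\psi\in[0,\vartheta]\cup[\pi-\vartheta,\pi].
\end{equation}
For $z\in\Sp$, consider the eight-dimensional space
\[
\mathcal V_z:=\{R\in\R^{3\times3}:\ R-w\otimes z\text{ is symmetric for some }w\perp z\}.
\]
Here necessarily $w=(R-R^T)z$. Let $\mathcal C_z\subset\mathcal V_z$ be the convex cone generated by the matrices $X(z,t)$ with $\psi(z,t)\in[\vartheta,\pi-\vartheta]$. The generators form a compact set on which the trace is positive. Hence $\mathcal C_z$ is closed, and $\abs R\lesssim\tr R$ on $\mathcal C_z$. Moreover $\mathcal C_{Sz}=S\mathcal C_zS^T$ for $S\in O(3)$, so that
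\begin{equation}\label{eq:lip}
\dist(R,\mathcal C_{z'})\lesssim\abs R\abs{z-z'}\qquad\text{for }R\in\mathcal C_z.
\end{equation}

\begin{lem}\label{l:cone}
\emph{(a)} $X(z,t)\in\mathcal C_z$ for every $t\neq\pm z$.

\emph{(b)} There is $\Lambda>0$ such that, if $R\in\mathcal V_z$, $s_i\geq0$ and $t_i\in\Sp$, then
\[
\dist(R,\mathcal C_z)\leq\sum_is_i\quad\Longrightarrow\quad R+\Lambda\sum_is_i\,t_i\otimes t_i\in\mathcal C_z.
\]
\end{lem}

Part (a) is the key point. The flow \eqref{eq:ode} pushes $\psi$ beyond the range of the generators. The stress left in the core can nevertheless be shared among tubes with other directions.

\begin{proof}
Fix a unit vector $e\perp z$. For $\psi,\beta\in\R$ put
\[
t_\psi:=\cos\psi\,z-\sin\psi\,e,\qquad[\beta,\psi]:=t_\beta\otimes t_\psi.
\]
Note that $[\beta+\pi,\psi+\pi]=[\beta,\psi]$. If $\psi_1\leq\psi\leq\psi_2<\psi_1+\pi$, then $t_\psi$ is a nonnegative combination of $t_{\psi_1}$ and $t_{\psi_2}$.

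For $\psi\in(0,\pi)$, the matrices $X(z,t_\psi)$ and $X(z,-t_\psi)$ are positive multiples of $[\psi-\alpha(\psi),\psi]$ and $[\psi+\alpha(\pi-\psi),\psi]$ respectively. Combining them in the first factor, we find
\begin{equation}\label{eq:c1}
[\beta,\psi]\in\mathcal C_z\quad\text{if }\psi\in[\vartheta,\pi-\vartheta]\text{ and }-\alpha(\pi-\psi)\leq\psi-\beta\leq\alpha(\psi).
\end{equation}
If $\abs\psi\leq\vartheta$ and $\abs{\psi-\beta}\leq\vartheta$, then $[\beta,\pm\vartheta]\in\mathcal C_z$ by \eqref{eq:c1}, because $3\vartheta\leq\min\alpha$. Combining in the second factor, and using \eqref{eq:c1} for the other values of $\psi$, we obtain
\begin{equation}\label{eq:c2}
[\beta,\psi]\in\mathcal C_z\quad\text{whenever }\abs{\psi-\beta}\leq\vartheta.
\end{equation}

(a) For a suitable $e$ we have $t=t_\psi$ with $\psi\in(0,\pi)$, and only the case $\psi\notin[\vartheta,\pi-\vartheta]$ needs proof. Then $X(z,t)$ is a positive multiple of $[\beta,\psi']$, where $\psi'\in\{\psi,\psi-\pi\}$ satisfies $\abs{\psi'}<\vartheta$, and $\beta=\psi'-\alpha(\psi)$. We have $\beta<\psi'<\theta_0$, and $\theta_0-\beta\leq\alpha(\theta_0)$ by \eqref{eq:vartheta}. So $[\beta,\psi']$ is a nonnegative combination of $[\beta,\beta]$ and $[\beta,\theta_0]$. These belong to $\mathcal C_z$ by \eqref{eq:c2} and \eqref{eq:c1}.

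(b) We show that each $t\otimes t$ is interior to $\mathcal C_z$ in $\mathcal V_z$. It belongs to $\mathcal C_z$ by \eqref{eq:c2}. If it were not interior, there would be a nonzero linear form $\ell$ on $\mathcal V_z$, nonnegative on $\mathcal C_z$, with $\ell(t\otimes t)=0$.

Let $\Pi$ be a plane containing $z$ and $t$, and let $t'\in\Pi$ be a unit vector orthogonal to $t$. By \eqref{eq:c2}, the function
\[
(s_1,s_2)\mapsto\ell\big((t+s_1t')\otimes(t+s_2t')\big)
\]
has a local minimum equal to zero at the origin. It is affine in each variable, so it vanishes identically. Thus $\ell=0$ on $\Pi\otimes\Pi$, and in particular $\ell(z\otimes z)=0$. Repeating the argument with $t=z$, we find that $\ell=0$ on $\Pi\otimes\Pi$ for every plane $\Pi$ containing $z$. These spaces span $\mathcal V_z$, a contradiction.

By compactness in $t$ and rotation invariance in $z$, there is $\Lambda$ such that $\Lambda\,t\otimes t+R'\in\mathcal C_z$ for all $R'\in\mathcal V_z$ with $\abs{R'}\leq1$. To conclude, write $R=R_0+(\sum s_i)R'$ with $R_0\in\mathcal C_z$ and $\abs{R'}\leq1$.
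\end{proof}

\subsection{Reduction of the stress}

A \emph{subsolution} is a pair $(u,R)$, smooth on $\overline\Omega$, with $u$ valued in $\Sp$, such that in $\Omega$
\begin{equation}\label{eq:sub}
\dv(T(u)+R)=0,\qquad R-f(u)\otimes u\text{ is symmetric},\qquad R\in\mathcal C_u.
\end{equation}
Since $f(u)=(R-R^T)u$, a subsolution satisfies
\begin{equation}\label{eq:control}
\abs{f(u)}+\abs R\lesssim\tr R.
\end{equation}

\begin{lem}\label{l:stepstat}
There exist $q\in(0,1)$ and $C$ with the following property. For every subsolution $(u,R)$ and $\eta>0$, there is a subsolution $(u',R')$ such that $u'$ is an $\eta$-perturbation of $u$ and
\[
\norm{\tr R'}_*\leq q\norm{\tr R}_*+\eta,\qquad\Vert\abs{\nabla(u'-u)}^2\Vert_*\leq C\norm{\tr R}_*+\eta.
\]
\end{lem}

\begin{proof}
Adding to $R$ a small positive multiple of $e_1\otimes e_1$, we may assume $\tr R>0$. We follow the procedure of \S~\ref{ss:residual}.

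By Carath\'eodory's theorem, $R(x_U)$ is a sum of at most eight positive multiples of generators of $\mathcal C_{u(x_U)}$. Write the term with the largest trace as $b_Uc_0X(u(x_U),t_U)$. This defines $b_U$ and $t_U$, and
\begin{equation}\label{eq:bU}
\frac{\tr R(x_U)}{8c_0\max\varrho}\leq b_U\leq\frac{\tr R(x_U)}{c_0\min\varrho}.
\end{equation}
The estimate on $\nabla(u'-u)$ follows from \eqref{eq:common} and \eqref{eq:bU}.

For every $c\in[0,c_0]$, the matrix $R(x_U)-b_UcX(u(x_U),t_U)$ lies in $\mathcal C_{u(x_U)}$. By continuity and \eqref{eq:lip}, there is a constant $\eta_s=o_s(1)$ such that
\begin{equation}\label{eq:near}
\dist\Big(R-\sum_Ub_UX_{0,U},\ \mathcal C_u\Big)\leq\eta_s\qquad\text{in }\Omega.
\end{equation}

Let $\widetilde R:=R+\sum_UN_{\e,U}$. The perturbations of $u$ have disjoint supports. So, by Proposition~\ref{p:insert}(iii), the pair $(u',\widetilde R)$ satisfies the first two conditions in \eqref{eq:sub}. In particular $\widetilde R\in\mathcal V_{u'}$. Moreover
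\begin{equation}\label{eq:Rtilde}
\Big|\widetilde R-\Big(R-\sum_Ub_UX_{0,U}\Big)-\sum_Ub_U\delta_{\e,U}X_{1,U}\Big|\leq\sum_U\omega_{\e,U}.
\end{equation}
By Lemma~\ref{l:cone}(a), $X_{1,U}\in\mathcal C_{z_{1,U}}$ in $U$. Combining this with \eqref{eq:near}, \eqref{eq:lip} and Proposition~\ref{p:insert}(i), we get
\[
\dist(\widetilde R,\mathcal C_{u'})\leq\eta_s+C_1\sum_U\omega_{\e,U},
\]
with $C_1$ independent of $\e$. Define
\[
R':=\widetilde R+\Lambda\eta_s\,e_1\otimes e_1+\Lambda C_1\sum_U\omega_{\e,U}\,t_U\otimes t_U.
\]
The added terms are symmetric. They are divergence free, because $\omega_{\e,U}$ is constant in the direction $t_U$. By Lemma~\ref{l:cone}(b), $(u',R')$ is a subsolution.

It remains to estimate $\tr R'$, which is nonnegative. By \eqref{eq:Rtilde} and \eqref{eq:trace},
\[
\tr R'\leq\Big(\tr R-\frac12\sum_Ub_Uc_U^2\Big)+\sum_Ub_U(\delta_{\e,U}-1)\tr X_{1,U}+\Lambda\eta_s+C_2\sum_U\omega_{\e,U},
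\]
with $C_2$ independent of $\e$. Let $q:=1-c_0/(16\max\varrho)$. By \eqref{eq:bU}, the first bracket is at most $q\tr R+o_s(1)$ outside $E$. It is at most $\tr R$ on $E$. Integrating over a ball and using \eqref{eq:M1}--\eqref{eq:M3}, we obtain
\[
\norm{\tr R'}_*\leq q\norm{\tr R}_*+o_s(1)+o_\e(1).
\]
Again we fix $s$ first, and then $\e$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorems~\ref{t:stat} and \ref{t:weak}]
For Theorem~\ref{t:stat} we first complete $u_0$ to a subsolution. If $u_0$ is constant, take $R_0=0$. In general, extend $g:=\dv(T(u_0)+f(u_0)\otimes u_0)$ to an element of $C_c^\infty(\R^3;\R^3)$, and set
\begin{equation}\label{eq:diag}
\mathcal Dg:=\operatorname{diag}\Big(\int_{-\infty}^{x_1}g_1\,dx_1,\ \int_{-\infty}^{x_2}g_2\,dx_2,\ \int_{-\infty}^{x_3}g_3\,dx_3\Big).
\end{equation}
Then $\dv\mathcal Dg=g$. By Lemma~\ref{l:cone}(b), we can take for $R_0$ the sum of $f(u_0)\otimes u_0-\mathcal Dg$ and a large constant multiple of $e_1\otimes e_1$.

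Now iterate Lemma~\ref{l:stepstat}, or Lemma~\ref{l:stepweak} in the case of Theorem~\ref{t:weak}, with parameters $\eta_j\leq\eta'q^j$. Here $\eta'>0$ is small. This gives maps $u_j$, and fields $R_j$ in the first case. Let $D_j$ be $\norm{\tr R_j}_*$ in the first case and $\norm{f(u_j)}_*$ in the second. Then $D_j\leq q^jD_0+j\eta'q^{j-1}$, and therefore
\begin{equation}\label{eq:cauchy}
\sum_j\Vert\abs{\nabla(u_{j+1}-u_j)}^2\Vert_*^{1/2}\lesssim(D_0+\eta')^{1/2}.
\end{equation}
The norm $\norm\cdot_*$ controls the $L^1(\Omega)$ norm. So $u_j$ converges strongly in $H^1$ to a map $u\in H^1(\Omega;\Sp)$, with $u-u_0\in H_0^1$ and $\norm{u-u_0}_{L^2}\leq\eta'/(1-q)$.

By \eqref{eq:cauchy}, $\Vert\abs{\nabla(u-u_j)}^2\Vert_*\to0$. Since each $u_j$ is smooth, this gives b). If $u_0$ is constant, then $D_0=0$, and \eqref{eq:cauchy} gives c) for small $\eta'$.

In both cases $f(u_j)\to0$ in $L^1$; in the first case this uses \eqref{eq:control}. The left-hand side of \eqref{eq:weak} is continuous under strong $H^1$ convergence of $\Sp$-valued maps, so $u$ is a weak solution. In the first case we also have $T(u_j)+R_j\to T(u)$ in $L^1$. Hence $\dv T(u)=0$, and $u$ is stationary.

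It remains to arrange a). Each of the finitely many cubes used at step $j$ contains two small balls on which the averages of $u_{j+1}\otimes u_{j+1}$ differ by more than $\tau$. These strict inequalities survive small perturbations in $L^2$. We choose the $\eta_i$ inductively, so small that for every $j$ they still hold for $u$. Every nonempty open subset of $\Omega$ contains a cube of step $j$ once $j$ is large, and a) follows.
\end{proof}

\appendix

\section{Proof of the profile lemma}\label{a:profile}

We prove Lemma~\ref{l:profile} in the coordinates $(\psi,\varphi)$. The residual of a map $\zeta(y)$ is represented by the covector
\[
\mathsf f(\zeta)=-\dv(\mathbf a_\zeta\nabla\zeta)+\tfrac12(\partial_z\mathbf a)_\zeta[\nabla\zeta].
\]
All the objects below depend smoothly on the admissible pair $(z,c)$, which ranges in a compact set. All the expansions may be differentiated with respect to it. They may also be differentiated in $y$, each derivative costing a factor $\yy^{-1}$.

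\emph{Step 1: the linear problem.} In this step $z$ is any point other than $\pm t$. The symbol of $\mathcal L_z$ is $A_z(\nu)$, written in coordinates. Let $H_z$ be the average of $A_z(\nu)^{-1}$ over the unit circle. Then $A_z(\nu)^{-1}-H_z\abs\nu^{-2}$ is homogeneous of degree $-2$ with zero mean on the circle. Its inverse Fourier transform is therefore homogeneous of degree $0$ and smooth away from the origin. So $\mathcal L_z$ has a fundamental solution
\[
G_z(y)=H_z\,\ell(y)+B_z(\theta),\qquad\ell(y):=-\frac1{2\pi}\log\abs y,
\]
where $B_z$ is smooth and is normalized to have mean zero.

For a covector $\mathsf p$ set
\[
\Xi_z:=r\nabla(G_z\mathsf p)=\partial_\theta(B_z\mathsf p)\otimes e_\theta-\frac1{2\pi}H_z\mathsf p\otimes e_r.
\]
The equation $\mathcal L_z(G_z\mathsf p)=\mathsf p\,\delta_0$ means that
\begin{equation}\label{eq:lin}
\partial_\theta\big((\mathbf a_z\Xi_z)e_\theta\big)=0,\qquad\int_0^{2\pi}(\mathbf a_z\Xi_z)e_r\,d\theta=-\mathsf p.
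\end{equation}
It follows that $\int_0^{2\pi}\mathbf a_z\Xi_z:\Xi_{z'}\,d\theta=\frac1{2\pi}\mathsf p\cdot H_{z'}\mathsf p$ for all $z'$. Differentiate this identity once with respect to $z'$, and once along the diagonal $z'=z$, with $\mathsf p$ fixed. We obtain
\begin{equation}\label{eq:env}
\int_0^{2\pi}\mathbf a_z[\Xi_z]\,d\theta=\frac{\mathsf p\cdot H_z\mathsf p}{2\pi},\qquad\int_0^{2\pi}(\partial_z\mathbf a)_z[\Xi_z]\,d\theta=-\frac{\mathsf p\cdot(\partial_zH_z)\mathsf p}{2\pi}.
\end{equation}

By rotation and reflection invariance, $H_z$ is diagonal and independent of $\varphi$. Its first entry is $h(\psi)$. Let $\gamma$ be the curve \eqref{eq:ode} and $\mathsf p(\sigma):=c\,m(\psi(\sigma))\,d\psi$. This covector represents $p_0$ at $\sigma=0$ and $p_1$ at $\sigma=1$. Since $m=h^{-1/2}$,
\begin{equation}\label{eq:ham}
\gamma'=H_\gamma\mathsf p,\qquad\mathsf p'=-\tfrac12\mathsf p\cdot(\partial_zH)_\gamma\mathsf p,\qquad\mathsf p\cdot H_\gamma\mathsf p=c^2.
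\end{equation}

\emph{Step 2: the neck.} For $\sigma=\e\ell(y)$ consider
\[
\zeta^*(y):=\gamma(\sigma)+\e B_{\gamma(\sigma)}(\theta)\mathsf p(\sigma)+\e^2P(\sigma,\theta),
\]
with $P$ to be determined. Let $\Xi(\sigma,\theta)$ denote $\Xi_z$ evaluated at $z=\gamma(\sigma)$, $\mathsf p=\mathsf p(\sigma)$. We have $r\partial_r=-\frac\e{2\pi}\partial_\sigma$. So $N:=r\nabla\zeta^*$ equals $\e\Xi+O(\e^2)$ by \eqref{eq:ham}, and
\[
r^2\mathsf f(\zeta^*)=\frac\e{2\pi}\partial_\sigma\big((\mathbf a_{\zeta^*}N)e_r\big)-\partial_\theta\big((\mathbf a_{\zeta^*}N)e_\theta\big)+\frac12(\partial_z\mathbf a)_{\zeta^*}[N].
\]
The right-hand side is a smooth function of $(\e,\sigma,\theta)$. Its term of order $\e$ vanishes by \eqref{eq:lin}. Its term of order $\e^2$ has the form
\[
-\partial_\theta\big(A_\gamma(e_\theta)\partial_\theta P\big)+J(\sigma,\theta),
\]
with $J$ independent of $P$. By \eqref{eq:lin}, \eqref{eq:env} and \eqref{eq:ham},
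\[
\int_0^{2\pi}J\,d\theta=-\frac{\mathsf p'}{2\pi}-\frac{\mathsf p\cdot(\partial_zH)_\gamma\mathsf p}{4\pi}=0.
\]
The operator acting on $P$ is elliptic and self-adjoint on the circle, and its kernel consists of the constants. Hence there is a unique $P$ with zero mean in $\theta$ that cancels the term of order $\e^2$. With this choice,
\begin{equation}\label{eq:neck}
\mathsf f(\zeta^*)=O(\e^3\abs y^{-2})\qquad\text{for }r_\e\leq\abs y\leq1/4.
\end{equation}

\emph{Step 3: the two ends.} Let $\chi$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ for $\abs y\leq1/8$ and to $0$ for $\abs y\geq1/4$. Let $\chi_\e(y):=1-\chi(y/(8r_\e))$. We redefine
\[
\sigma(y):=\e\,\chi(y)\,(\ell*\delta_\e)(y).
\]
Since $\ell*\delta_\e=\ell$ for $\abs y\geq r_\e$, this agrees with Step~2 for $r_\e\leq\abs y\leq1/8$. Also $\sigma=1+O(\e)$ for $\abs y\leq4r_\e$. We let $v$ be the map with coordinates
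\[
\zeta(y):=\gamma(\sigma)+\e\chi\,(B_{\gamma(\sigma)}*\delta_\e)(y)\,\mathsf p(\sigma)+\e^2\chi\chi_\e P(\sigma,\theta).
\]
The convolution is computed with the subscript of $B$ frozen. We define $\kappa$ by
\[
\mathcal L_z\big(\chi G_z\mathsf p(0)\big)=\mathsf p(0)\delta_0-\kappa,
\]
where $z=\gamma(0)$. Integrating gives $\int\kappa=p_0$.

The objects $B$ and $P$ are uniquely determined, so they inherit the reflection symmetry, and the cutoffs are radial. Property (a) follows. Property (b) follows from the bounds $\abs{\nabla^j\sigma}\lesssim\e\yy^{-j}$ for $j\geq1$ and $\abs{\nabla^j(B*\delta_\e)}\lesssim\yy^{-j}$ for $j\geq0$.

For (c) we distinguish three regions.
\begin{itemize}
\item Let $\abs y\leq4r_\e$. For $j=1,2$ we have $\nabla^j\zeta=\e\nabla^j(G_\gamma*\delta_\e)\mathsf p+O(\e^2r_\e^{-j})$, where $\gamma$ and $\mathsf p$ are frozen in the first term. Hence $\mathsf f(\zeta)=\e\delta_\e\mathsf p(1)+O(\e^2r_\e^{-2})$.
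\item Let $4r_\e\leq\abs y\leq1/8$. Then $\zeta-\zeta^*=\e(G_\gamma*\delta_\e-G_\gamma)\mathsf p$, and the $j$-th derivatives of this difference are $O(\e r_\e\abs y^{-1-j})$. With frozen coefficients, it is annihilated by $\mathcal L_\gamma$. So $\mathsf f(\zeta)-\mathsf f(\zeta^*)=O(\e^2r_\e\abs y^{-3})$, and we use \eqref{eq:neck}.
\item Let $1/8\leq\abs y\leq1/4$. Then $\zeta=z+\e\chi G_z\mathsf p(0)+O(\e^2)$, so that $\mathsf f(\zeta)=-\e\kappa+O(\e^2)$.
\end{itemize}
In the first and third regions, $v$ is within $O(\e)$ of $z_1$ and $z$ respectively. Converting covectors into vectors therefore gives (c).

\emph{Step 4: the total stress.} In the second region, $r\nabla\zeta=\e\Xi+O(\e^2+\e r_\e/r)$. The other two regions carry energy $O(\e^2)$. By \eqref{eq:env} and \eqref{eq:ham},
\begin{equation}\label{eq:energy}
\int W(v,\nabla v)\,dy=\e^2\frac{c^2}{4\pi}\log\frac1{r_\e}+O(\e^2)=\frac\e2c^2+O(\e^2).
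\end{equation}
Let $\Delta:=\int T(v)\,dy-\e(X_0-X_1)$. For $j=1,2$, identity \eqref{eq:force} gives
\[
\Delta_{ij}=\int T_{ij}(v)\,dy=-\int y_j\,f(v)\cdot\partial_iv\,dy=O(\e^2),
\]
because $\abs y\abs{\nabla v}\lesssim\e$ and $\int\abs{f(v)}\lesssim\e$. By \eqref{eq:torque}, the matrix $\int(T(v)+f(v)\otimes v)\,dy$ is symmetric. By (b) and (c),
\[
\int f(v)\otimes v\,dy=\e(p_1\otimes z_1-p_0\otimes z)+O(\e^2).
\]
In view of \eqref{eq:Xsym}, $\Delta$ is symmetric up to $O(\e^2)$. Only the entry $\Delta_{33}$ remains. Since $T_{33}(v)=W(v,\nabla v)$, it is $O(\e^2)$ by \eqref{eq:energy} and \eqref{eq:trace}. This proves (d).\qed

\section{Symmetric solutions of the divergence equation}\label{a:div}

We prove Lemma~\ref{l:div}, dropping the index $\e$. Call a field on $\R^3\times\T$ \emph{negligible} if each of its $x$-derivatives tends to zero in $L^1(\T)$, uniformly in $x$. For $g\colon\T\to\R^3$, let $w$ be the mean-zero solution of $\Delta_yw=g-\int_{\T}g$, and set
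\[
\mathcal Rg:=\nabla_yw+(\nabla_yw)^T-(\dv_yw)I.
\]
This matrix is symmetric, and $\dv_y\mathcal Rg=g-\int_{\T}g$. The operator $\mathcal R$ is bounded on $L^1(\T)$, and $\mathcal R\dv_y$ is bounded on $L^{3/2}(\T)$.

\emph{Step 1: the fast divergence.} We find a negligible symmetric field $\Sigma^0$ with $\dv_y\Sigma^0=\dv_yY$. For the part $Y^1$ we take $\mathcal R\dv_yY^1$.

For $g=\dv_yY^0$ we use polar coordinates. By \eqref{eq:notorque}, the function
\[
s(r,\theta):=r\int_0^\theta(g\cdot e_\theta)(r,\theta')\,d\theta'
\]
is periodic in $\theta$. We have $\dv_y(s\,e_\theta\otimes e_\theta)=(g\cdot e_\theta)e_\theta-(s/r)e_r$. This holds across the origin, since $s=O(r)$. Hence
\[
\tilde g:=g-\dv_y(s\,e_\theta\otimes e_\theta)
\]
has no component along $e_\theta$, has integral zero, and satisfies $\int\abs s+\int\abs y\abs{\tilde g}\lesssim\int\abs y\abs g$. Let
\[
F(r,\theta):=-\frac1r\int_r^{1/4}\tilde g(r',\theta)\,r'dr'\quad\text{for }r\leq\frac14,
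\]
extended by zero. Then $\int\abs F\leq\int\abs y\abs{\tilde g}$. For every test field $\Phi$,
\[
-\int F\cdot\partial_r\Phi\,dy=\int\tilde g\cdot(\Phi-\Phi(0))\,dy=\int\tilde g\cdot\Phi\,dy,
\]
so $\dv_y(F\otimes e_r)=\tilde g$. The field
\[
s\,e_\theta\otimes e_\theta+F\otimes e_r+F_3\,e_r\otimes e_3
\]
is symmetric, and its $y$-divergence is $g$. It depends linearly on $g$ through an operator independent of $x$, so it is negligible.

\emph{Step 2: the slow divergence.} Let $g_1:=\dv_x(Y-\Sigma^0)$ and $g_{j+1}:=-\dv_x\mathcal Rg_j$ for $j=1,2,3$. Each $x$-derivative of these fields is bounded in $L^1(\T)$. The mean $\bar g_1(x)$ of $g_1$ tends to zero uniformly, and $g_2,g_3,g_4$ have mean zero. The field $g_4$ is uniformly bounded, because the Fourier symbol of $\mathcal R$ is $O(\abs k^{-1})$ and $\sum_{k\in\mathbb Z^2\setminus\{0\}}\abs k^{-3}<\infty$. The chain rule gives, in the sense of distributions,
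\[
\dv[Y(x,\lambda x')]=\dv[\widetilde\Sigma(x,\lambda x')]+\bar g_1(x)+\lambda^{-3}g_4(x,\lambda x'),
\]
where $\widetilde\Sigma:=\Sigma^0+\sum_{j=1}^3\lambda^{-j}\mathcal Rg_j$ is symmetric and negligible. As $\widetilde\Sigma$ has compact support in $x$, it is bounded by
\[
\tilde\omega(y):=\int_{\R^3}\big|\partial_{x_1}\partial_{x_2}\partial_{x_3}\widetilde\Sigma(x,y)\big|\,dx,\qquad\text{and }\int_{\T}\tilde\omega\to0.
\]

\emph{Step 3: smoothing.} For fixed $\e$, let $\Sigma^1$ be a mollification of $x\mapsto\widetilde\Sigma(x,\lambda x')$. It is bounded by a smooth periodic function of $\lambda x'$ with the same mean as $\tilde\omega$. The function $\dv[Y(x,\lambda x')]$ is smooth. So, if the mollification scale is small enough, the remainder
\[
g^1:=\dv[Y(x,\lambda x')]-\dv\Sigma^1
\]
is smooth, is supported in a fixed compact set, and tends to zero uniformly as $\e\to0$. With $\mathcal D$ as in \eqref{eq:diag}, the field $\Sigma:=\Sigma^1+\mathcal Dg^1$ has the required properties.\qed

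\end{document}
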